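# On real structures and Galois conjugates of Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct rigid Fano manifolds whose homotopy types detect automorphisms of the field $\mathbb C$. In the first example, Galois conjugate Fano manifolds are not homotopy equivalent, and one manifold can have arbitrarily many homotopy types among its conjugates. In the second, a Fano manifold is not homotopy equivalent to any compact complex manifold with a real structure. In the third, a Fano manifold has a real structure, but no compact Kähler manifold of its homotopy type has a maximal one. The first two phenomena also occur for simply connected Calabi–Yau manifolds.

## §0. Introduction

Applying an automorphism of $\mathbb C$ to the equations of a projective manifold $X$ gives a *conjugate* manifold. A basic problem is to decide how much topology it shares with $X$. For complex conjugation this problem belongs to real algebraic geometry, since a *real structure*, that is, an anti-holomorphic involution, identifies $X$ with its conjugate $\bar X$. A real structure is *maximal* if its fixed set has the same total mod 2 Betti number as $X$.

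Kharlamov and Kulikov [KK] asked whether every deformation class contains a real manifold, and whether every class with a real member has a maximal one. They answered both questions negatively, using ball quotients. Further non-real classes were found by Catanese [Ca], and further failures of maximality, for Hilbert squares, by Kharlamov and Răsdeaconu [KR]. By strong rigidity, the obstructions of [KK] belong to the homotopy type, and they are carried by the fundamental group.

The fundamental group also distinguishes the conjugate varieties of Serre [Se] and of Bauer, Catanese and Grunewald [BCG]. Abelson [Ab] gave examples with the same finite fundamental group. Charles [Ch] and Schreieder [Sc] distinguished conjugate varieties, including simply connected ones, by their cohomology algebras, which retain information about abelian varieties used in the construction. For the non-compact case of character varieties, see [SZ].

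Fano manifolds lie at the opposite end of the classification. They are simply connected and form finitely many families in each dimension. To our knowledge, it was unknown whether conjugate Fano manifolds are always homeomorphic, and whether every Fano manifold is homeomorphic to a real one. We show that both statements fail, even up to homotopy:

- a Fano manifold can have arbitrarily many pairwise homotopy inequivalent conjugates (Theorem 4.1);
- the homotopy type of a Fano manifold need not contain any compact complex manifold with a real structure (Theorem 4.2);
- the homotopy type of a real Fano manifold need not contain any maximal real Kähler manifold (Theorem 4.3).

In particular, both questions of [KK] have negative answers for Fano manifolds, even when deformations through arbitrary compact complex manifolds are allowed. Our examples are rigid and have algebraic cell decompositions. Their conjugates have the same integral cohomology ring and the same Chern classes.

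The construction starts from a known feature of the adjoint representation of $SL_p$ for odd $p$: it commutes with no orthogonal transformation of determinant $-1$. This has been used to produce homomorphisms that are conjugate element by element but not globally; see Larsen [La] and Wang [Wa]. We turn it into a homotopy invariant by means of a finite $p$-subgroup, following the approach to classifying spaces of [DZ] and [JMO]. The study of Galois symmetries of classifying spaces goes back to Sullivan [Su].

The manifolds are constructed in Section 1. In Section 2 we determine how homotopy equivalences act on their tautological Chern classes, and in Section 3 we obtain the obstruction. Section 4 contains the three examples. Section 5 treats Calabi–Yau manifolds and ends with some remarks.

## §1. Bundles of isotropic subspaces over Grassmannians

Let $p\ge5$ be a prime. Put
$$m=\frac{p^2-1}{2},\qquad e=\frac{m(m-1)}2,\qquad p^*=(-1)^{(p-1)/2}p .$$
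Since $4$ divides $m$, both $m$ and $e$ are even.

Equip $\mathfrak g=\mathfrak{sl}_p(\mathbb C)$ with the form $\operatorname{tr}(ab)$. The variety of its maximal isotropic subspaces, which have dimension $m$, has two components $F^+$ and $F^-$. Each is a homogeneous space of $SO(\mathfrak g)$, of dimension $e$ and Picard number one. Since $m$ is even, two subspaces lie in the same component if and only if their intersection has even dimension. The connected group $GL_p$ acts on $\mathfrak g$ by conjugation and preserves each component.

**Lemma 1.1.** *An automorphism $\sigma$ of $\mathbb C$, acting on matrix entries, preserves $F^+$ and $F^-$ if it fixes $\sqrt{p^*}$, and interchanges them otherwise.*

*Proof.* Take the basis of $\mathfrak g$ formed by the matrices $E_{ab}$, $a\ne b$, and $E_{aa}-E_{a+1,a+1}$. Its Gram matrix consists of $p(p-1)/2$ hyperbolic blocks and the Cartan matrix of type $A_{p-1}$. Its determinant is therefore $p^*$.

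Given a maximal isotropic subspace $W$, choose a hyperbolic basis $w_1,w^1,\dots,w_m,w^m$ of $\mathfrak g$ with all $w_i\in W$. Let $\Delta(W)$ be its determinant with respect to the first basis. The stabilizer of $W$ in $O(\mathfrak g)$ lies in $SO(\mathfrak g)$, so $\Delta(W)$ is well defined. Comparing Gram determinants gives $\Delta(W)^2p^*=1$, and a reflection changes the sign of $\Delta$. Thus the two values of $\Delta$ distinguish the components. Finally, $\Delta(\sigma W)=\sigma\Delta(W)$. ∎

Let $B$ be the Grassmannian of $p$-dimensional subspaces of $\mathbb C^{p+q}$. Let $U$ be its tautological bundle and $V$ the bundle of traceless endomorphisms of $U$. For $\delta=\pm$ denote by
$$\operatorname{pr}:X^\delta_{p,q}\longrightarrow B$$
the bundle with fibre $F^\delta$ associated with $U$. On its total space there is a tautological maximal isotropic subbundle $W\subset V$; we omit pull-backs from the notation. Put
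$$h=c_1(U^\vee),\qquad \eta=c_1(W^\vee).$$

**Proposition 1.1.** *Suppose that $p+q>(p-1)(m-1)$. Then $X=X^\delta_{p,q}$ is a Fano manifold of dimension $pq+e$ and Picard number two, and $-K_X$ is globally generated. It is rigid, in the sense that $H^1(X,T_X)=0$, and it has an algebraic cell decomposition. The manifolds $X^+_{p,q}$ and $X^-_{p,q}$ are defined over $\mathbb Q(\sqrt{p^*})$ and are interchanged by the nontrivial automorphism of this field.*

*Proof.* The relative tangent bundle is $\Lambda^2W^\vee$. Hence
$$c_1(X)=(p+q)h+(m-1)\eta. \tag{1.1}$$
Every weight of $\Lambda^m\mathfrak g$ is a sum of distinct roots, so its coordinates are at least $-(p-1)$. Consequently $\Lambda^mV^\vee\otimes\mathcal O_B(p-1)$ is a sum of polynomial Schur functors of $U^\vee$, and is globally generated. So is its quotient $\det W^\vee\otimes\mathcal O_B(p-1)$, which is also relatively ample. By (1.1), $-K_X$ is the sum of a positive multiple of this line bundle and a positive multiple of $\mathcal O_B(1)$. It is therefore ample and globally generated.

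We have $R\operatorname{pr}_*\mathcal O_X=\mathcal O_B$ and $R\operatorname{pr}_*T_{X/B}=\Lambda^2V$. The last bundle is a sum of bundles $S_\lambda U^\vee$ with $\lambda_p\ge-2$. By Bott's theorem [Bo], $S_\lambda U^\vee$ has no higher cohomology when $\lambda_p\ge -q$, and $H^1(B,T_B)=0$. Thus $H^1(X,T_X)=0$.

The bundle is trivial over each Schubert cell of $B$, which gives the cell decomposition. The disjoint union of $X^+_{p,q}$ and $X^-_{p,q}$ is defined over $\mathbb Q$, so the last assertion follows from Lemma 1.1. ∎

**Lemma 1.2.** *The ring $H^*(X;\mathbb Q)$ is free over $H^*(B;\mathbb Q)$ and is generated by the Chern classes of $U$ and $W$. The subgroup $H^2(B;\mathbb Z)$ is a direct summand of $H^2(X;\mathbb Z)$. Moreover,*
$$\int_Xh^{pq}\eta^e\neq0,\qquad\qquad \int_Xh^a\eta^b=0\quad\text{for odd }b .$$

*Proof.* The Chern classes of $W$ generate $H^*(F^\delta;\mathbb Q)$, so the first assertion follows from the Leray–Hirsch theorem. The quotient $H^2(X;\mathbb Z)/H^2(B;\mathbb Z)$ embeds in $H^2(F^\delta;\mathbb Z)\cong\mathbb Z$, which gives the second. The first integral is nonzero because $h$ is ample on $B$ and $\eta$ is ample on the fibres.

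Choose a Hermitian metric on $U$ and send each isotropic subspace $W$ to its Hermitian adjoint $W^*$. Since $W\cap W^*=0$, this is a diffeomorphism of $X$ over $B$. It is anti-holomorphic on the fibres, so its degree is $(-1)^e=1$. It fixes $h$ and sends $\eta$ to $-\eta$. This proves the last formula. ∎

We also allow $q=\infty$. Then $B=BU(p)$, and
$$X^\delta_{p,\infty}=EU(p)\times_{U(p)}F^\delta$$
is a simply connected space with finitely generated homotopy groups. The first two assertions of Lemma 1.2 remain valid.

## §2. Homotopy equivalences and Chern classes

Fix primes $p_1,\dots,p_r\ge5$, not necessarily distinct. For a sequence of signs $\delta=(\delta_1,\dots,\delta_r)$ put
$$X_q(\delta)=\prod_i X^{\delta_i}_{p_i,q}.$$
We write $U_i,W_i,h_i,\eta_i,m_i$ for the objects attached to the $i$-th factor, and assume that $q\ge 2m_i$ for all $i$.

Call a submanifold $Z\subset X_q(\delta)$ *admissible* if $\dim Z\ge 2q+3$ and $Z$ is obtained from $X_q(\delta)$ by successively taking smooth ample divisors. We include the case $Z=X_q(\delta)$.

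Denote by $s_k$ the complete symmetric polynomial of degree $k$, and by $s_k(U_i)$ its value on the Chern roots of $U_i$. The Lefschetz hyperplane theorem, Lemma 1.2 and the standard topology of Grassmannians give two facts about an admissible $Z$.

**(a)** The inclusion $Z\to X_\infty(\delta)$ is $(2q+1)$-connected. In particular, it induces an isomorphism on integral cohomology in degrees at most $2q$.

**(b)** The kernel of $H^{2q+2}(X_\infty(\delta);\mathbb Q)\to H^{2q+2}(Z;\mathbb Q)$ is spanned by the classes $s_{q+1}(U_i)$.

Let $T$ be the diagonal torus of $\prod U(p_i)$. Then $H^*(BT;\mathbb Z)=\mathbb Z[x]$, where the variables $x_a$ are divided into $r$ *blocks* of sizes $p_i$. A *tournament* $\tau$ is a choice of a sign $\tau_{ab}$ for every pair $a<b$ in the same block.

A $T$-invariant maximal isotropic subspace of $\mathfrak{sl}_{p_i}$ is the sum of one root space from each pair of opposite roots and a maximal isotropic subspace of the diagonal matrices. Thus a $T$-fixed point of $\prod F^{\delta_i}$ determines a tournament $\tau$. Every tournament occurs, because the diagonal part can be chosen in either of its two families.

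Such a fixed point defines a map $BT\to X_\infty(\delta)$, and hence a homomorphism
$$\alpha_\tau:H^*(X_\infty(\delta);\mathbb Z)\to\mathbb Z[x].$$
It satisfies
$$\alpha_\tau c(U_i)=\prod_a(1+x_a),\qquad \alpha_\tau c(W_i)=\prod_{a<b}\bigl(1+\tau_{ab}(x_a-x_b)\bigr),$$
with indices in the $i$-th block. By Lemma 1.2, $\alpha_\tau$ depends only on $\tau$.

Now let $Z\subset X_q(\delta)$ and $Z'\subset X_q(\delta')$ be admissible, and let $f:Z\to Z'$ be a homotopy equivalence. We put a dash on objects belonging to $Z'$. By (a), $f$ induces a multiplicative isomorphism
$$\varphi:H^{\le2q}(X_\infty(\delta');\mathbb Z)\to H^{\le2q}(X_\infty(\delta);\mathbb Z).$$

**Proposition 2.1.** *Suppose that $q$ is sufficiently large in terms of $p_1,\dots,p_r$. Then there are a permutation $\theta$ with $p_{\theta(i)}=p_i$ and signs $\varepsilon_i,\nu_i$ such that, for all $\tau$, $i$ and $k$,*
$$\alpha_\tau\varphi\, c_k(U'_{\theta(i)})=\varepsilon_i^k\,\alpha_\tau c_k(U_i),\tag{2.1}$$
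$$\alpha_\tau\varphi\, c_k(W'_{\theta(i)})=\nu_i^k\,\alpha_\tau c_k(W_i).\tag{2.2}$$
*In particular, $f^*h'_{\theta(i)}=\varepsilon_ih_i$ and $f^*\eta'_{\theta(i)}=\nu_i\eta_i$.*

We use the following weak form of a theorem of Brownawell and Masser [BM]. Let $u_1,\dots,u_M$ be nonzero rational functions on a smooth projective complex curve of genus $g$, with all zeros and poles in a finite set $\Sigma$. If their sum vanishes and no proper nonempty subsum does, then
$$\deg(u_i/u_j)\le M^2(|\Sigma|+2g)\quad\text{for all } i,j. \tag{2.3}$$

**Lemma 2.1.** *For $q$ sufficiently large in terms of $p_1,\dots,p_r$, there are $\theta$ and signs $\varepsilon_i$ satisfying (2.1).*

*Proof.* First fix $\tau$. For each $j$, write
$$\alpha_\tau\varphi\,c(U'_j)=\prod_{a=1}^{p_j}(1+x'_{j,a}),$$
meaning that the term of degree $k$ is the $k$-th elementary symmetric function of elements $x'_{j,a}$ algebraic over $\mathbb C(x)$. Define the Chern roots of $\alpha_\tau\varphi\,c(W'_j)$ in the same way. The relation $c(W'_j)c(W_j'^\vee)=c(V'_j)$ shows that these are
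$$\pm(x'_{j,a}-x'_{j,b}),\ \text{one for each } a<b,\ \text{and zeros.}\tag{2.4}$$
Since $\varphi$ is surjective, the symmetric functions of each block of variables $x_a$ are algebraic over $\mathbb C(x')$. Hence the elements $x'_{j,a}$ are algebraically independent.

The class $s_{q+1}(U'_j)$ vanishes on $Z'$. By (b), there are constants $\gamma_{ji}$ such that
$$s_{q+1}(x'_j)=\sum_i\gamma_{ji}\,s_{q+1}(x_i),\tag{2.5}$$
where $x_i$ and $x'_j$ stand for whole blocks. Expand both sides by the formula
$$s_{q+1}(z_1,\dots,z_p)=\sum_a z_a^q\,\frac{z_a^p}{\prod_{b\ne a}(z_a-z_b)} .$$
Then (2.5) becomes a vanishing sum of nonzero terms $z^qR_z$, where $z$ is one of the $x_a$ or $x'_{j,a}$. Split it into minimal vanishing subsums.

Restrict to the preimage of a general line in the splitting cover of the $x$-space. This gives a curve on which the subsums remain minimal and nonconstant ratios $z/\tilde z$ remain nonconstant. The curve has degree at most $\prod p_i!$ over the line. It is branched only at infinity and at the zeros of discriminants of bounded degree. Its genus and the degrees of all the functions $z$ and $R_z$ are therefore bounded in terms of the $p_i$ alone.

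If $z/\tilde z$ is nonconstant, the ratio of the corresponding terms has degree at least $q-\deg R_z-\deg R_{\tilde z}$. So for large $q$, (2.3) forces all the elements $z$ in one minimal subsum to be proportional.

The $x_a$ are pairwise non-proportional, and so are the $x'_{j,a}$. Each minimal subsum therefore has two terms, one of each kind. Thus every $x'_{j,a}$ is a constant multiple of some variable $x_c$, and
$$\prod_{b\ne a}(x'_{j,a}-x'_{j,b})\quad\text{is proportional to}\quad\prod_{d\ne c}(x_c-x_d),$$
where $d$ runs over the block of $c$. By unique factorization, the whole block $x'_j$ is one block of variables multiplied by a common constant. This gives (2.1) for our $\tau$, with a permutation $\theta$ and constants $\varepsilon_i\in\mathbb C^*$ which might depend on $\tau$.

To remove this dependence, write $\varphi(h'_j)=\sum_i(a_ih_i+b_i\eta_i)$. The coefficients of the linear form $\alpha_\tau(\eta_i)$ add up to zero. Summing coefficients over each block, we find that $a_i=\varepsilon_i$ if $\theta(i)=j$, and $a_i=0$ otherwise. Hence $\theta$ and $\varepsilon_i$ do not depend on $\tau$.

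When all $\tau_{ab}=1$, the map $\alpha_\tau$ is injective on $H^2$. Thus $\varphi(h'_{\theta(i)})=\varepsilon_ih_i$. Both $h'_{\theta(i)}$ and $h_i$ are primitive integral classes by Lemma 1.2, so $\varepsilon_i=\pm1$. ∎

*Proof of Proposition 2.1.* It remains to prove (2.2). Fix $i$, put $p=p_i$, and number the variables of the $i$-th block $x_1,\dots,x_p$. By (2.1) and (2.4), the nonzero Chern roots of $\alpha_\tau\varphi\,c(W'_{\theta(i)})$ are $\tau'_{ab}(x_a-x_b)$, for some signs $\tau'_{ab}$ depending on $\tau$.

Express the image under $\varphi$ of the third power sum of $W'_{\theta(i)}$ as a rational polynomial in the power sums of the bundles $U_j$ and $W_j$. Apply $\alpha_\tau$, set the variables of the other blocks to zero, and replace $x_a$ by $x_a-\bar x$, where $\bar x=\frac1p\sum x_a$. We obtain
$$\sum_{a<b}\tau'_{ab}(x_a-x_b)^3=\nu\sum_{a<b}\tau_{ab}(x_a-x_b)^3+A_1y^3+A_2yQ+A_3\sum_a(x_a-\bar x)^3, \tag{2.6}$$
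where
$$y=\sum_{a<b}\tau_{ab}(x_a-x_b),\qquad Q=\sum_{a<b}(x_a-x_b)^2 .$$
The constants $\nu,A_1,A_2,A_3$ do not depend on $\tau$. The first two sums in (2.6) contain no square-free monomials. We test the identity on three tournaments.

1. Since $p$ is odd, there is a tournament with $y=0$: choose the root $x_a-x_b$ whenever $b-a\in\{1,\dots,(p-1)/2\}$ modulo $p$. The coefficient of $x_1x_2x_3$ in $\sum(x_a-\bar x)^3$ is $12/p^2$. Hence $A_3=0$.
2. Change the sign $\tau_{12}$ in this tournament. Then $y=\pm2(x_1-x_2)$, and the coefficient of $x_1x_3x_4$ gives $A_2=0$.
3. Take all $\tau_{ab}=1$. Then $y$ involves $p-1\ge4$ variables, so $y^3$ contains square-free monomials. Hence $A_1=0$.

Comparing coefficients of $x_a^2x_b$ now gives $\tau'_{ab}=\nu\tau_{ab}$ for every $\tau$. So $\nu=\pm1$, and (2.2) holds with $\nu_i=\nu$. The last assertion of the proposition follows by taking all $\tau_{ab}=1$. ∎

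## §3. The Heisenberg group and the sign of a component

In the next two lemmas $p\ge5$ is a single prime. Let $\Gamma\subset U(p)$ be generated by the cyclic permutation matrix and $\operatorname{diag}(1,\zeta,\dots,\zeta^{p-1})$, where $\zeta=\exp(2\pi i/p)$. This is the Heisenberg group of order $p^3$ and exponent $p$. Denote its given representation by $\rho_+$ and the complex conjugate representation by $\rho_-$.

Under either representation, $\mathfrak g$ splits into lines $\mathfrak g_\chi$, one for each of the $p^2-1$ nontrivial homomorphisms $\chi:\Gamma\to\mathbb C^*$. These lines are spanned by the non-central elements of $\Gamma$. The trace form pairs $\mathfrak g_\chi$ with $\mathfrak g_{\chi^{-1}}$. The invariant maximal isotropic subspaces are therefore exactly
$$W_S=\bigoplus_{\chi\in S}\mathfrak g_\chi ,$$
where $S$ is a *half-system*: a set containing one character from each pair $\{\chi,\chi^{-1}\}$.

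Write $\operatorname{sgn}(\rho_\varepsilon,S)=\delta$ if the subspace $W_S$ for the representation $\rho_\varepsilon$ belongs to $F^\delta$. Since $U(p)$ is connected, this sign is unchanged when $\rho_\varepsilon$ is replaced by an equivalent representation. Inverting one character of $S$ changes the sign, so both signs occur.

**Lemma 3.1.** *For $\varepsilon,\nu=\pm1$,*
$$\operatorname{sgn}(\rho_\varepsilon,S^\nu)=\varepsilon^{(p-1)/2}\operatorname{sgn}(\rho_+,S).$$

*Proof.* Since $W_S\cap W_{S^{-1}}=0$, replacing $S$ by $S^{-1}$ preserves the sign. Complex conjugation of matrix entries takes the subspace attached to $(\rho_+,S)$ to the one attached to $(\rho_-,S^{-1})$. By Lemma 1.1, it multiplies the sign by $(-1)^{(p-1)/2}$. ∎

Choose a CW model of $B\Gamma$ with finite skeleta $K_D$. Let $g$ be a map to $X^\delta_{p,\infty}$, defined on $B\Gamma$ or on some $K_D$ with $D>2m$. We say that $g$ *has type* $(\rho_\varepsilon,S)$ if the classes
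$$g^*c_k(U)-c_k(\rho_\varepsilon),\qquad g^*c_k(W)-c_k(W_S)\qquad(k\le m)$$
in $H^{2k}(\Gamma;\mathbb Z)$ restrict to zero on every cyclic subgroup of $\Gamma$.

We shall use the theorem of Dwyer and Zabrodsky [DZ]: for a finite $p$-group $\Gamma$ and a compact Lie group $G$, the natural map from conjugacy classes of homomorphisms $\Gamma\to G$ to $[B\Gamma,BG]$ is a bijection.

**Lemma 3.2.** *There is an integer $D(p)>2m$ with the following property. If a map $K_{D(p)}\to X^\delta_{p,\infty}$ has type $(\rho_\varepsilon,S)$, then $\delta=\operatorname{sgn}(\rho_\varepsilon,S)$.*

*Proof.* First let $g$ be a map of this type defined on all of $B\Gamma$. By [DZ], the bundles $g^*U$ and $g^*W$ come from unitary representations $\rho$ and $\omega$ of $\Gamma$.

A representation of $\mathbb Z/p$ of given dimension is determined by its total Chern class $\prod(1+a_jt)\in\mathbb F_p[t]$. Since $\Gamma$ has exponent $p$, the type of $g$ determines the characters of $\rho$ and $\omega$. Hence
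$$\rho\cong\rho_\varepsilon,\qquad\omega\cong\bigoplus_{\chi\in S}\chi .$$

Let $\mathfrak g_{\mathbb R}$ be the Euclidean space of traceless Hermitian matrices. By $w\mapsto w+w^*$, every maximal isotropic subspace of $\mathfrak g$ is identified with $\mathfrak g_{\mathbb R}$. In this way maximal isotropic subspaces correspond to orthogonal complex structures on $\mathfrak g_{\mathbb R}$, and the components $F^\pm$ correspond to its two orientations.

Give $\mathfrak g_{\mathbb R}$ the orientation corresponding to $F^\delta$. On $X^\delta_{p,\infty}$, the oriented real bundle underlying $W$ is then isomorphic to the bundle associated with $U$ and $\mathfrak g_{\mathbb R}$. Pulling back by $g$, we see that the two homomorphisms
$$\omega_{\mathbb R},\ \operatorname{Ad}\rho:\Gamma\longrightarrow SO(2m)$$
have homotopic classifying maps. By [DZ] they are conjugate in $SO(2m)$. Thus $F^\delta$ contains an $\operatorname{Ad}\rho$-invariant subspace isomorphic to $\omega$. This subspace must be $W_S$, so $\delta=\operatorname{sgn}(\rho_\varepsilon,S)$.

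There are only finitely many triples $(\delta,\varepsilon,S)$. It therefore suffices to show that if maps of a given type exist on all the skeleta, then one exists on $B\Gamma$.

For $D>2m$, let $\mathcal A_D$ be the set of homotopy classes of maps $K_D\to X^\delta_{p,\infty}$ which have that type and extend to $K_{D+1}$. It is nonempty by assumption. It is finite by obstruction theory, since the target is simply connected and the groups
$$H^k(K_{D+1};\pi_kX^\delta_{p,\infty})=H^k(\Gamma;\pi_kX^\delta_{p,\infty}),\qquad1\le k\le D,$$
are finite. Hence the inverse limit of the sets $\mathcal A_D$ is nonempty. By the homotopy extension property, an element of this limit gives the required map on $B\Gamma$. ∎

We return to the notation of §2.

**Theorem 3.1.** *There is an integer $q_0=q_0(p_1,\dots,p_r)$ such that the following holds for $q\ge q_0$. Let $Z\subset X_q(\delta)$ and $Z'\subset X_q(\delta')$ be admissible, and let $f:Z\to Z'$ be a homotopy equivalence. Then there are a permutation $\theta$ with $p_{\theta(i)}=p_i$ and signs $\varepsilon_i,\nu_i$ such that*
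$$f^*h'_{\theta(i)}=\varepsilon_ih_i,\qquad f^*\eta'_{\theta(i)}=\nu_i\eta_i,$$
*and*
$$\delta'_{\theta(i)}=\varepsilon_i^{(p_i-1)/2}\,\delta_i. \tag{3.1}$$

*Proof.* Choose $q_0$ so that Proposition 2.1 applies and $2q_0\ge D(p_i)$ for all $i$. Take $\theta,\varepsilon_i,\nu_i$ from that proposition. Only (3.1) remains to be proved.

Fix $i$, put $p=p_i$, and choose $S$ with $\operatorname{sgn}(\rho_+,S)=\delta_i$. The $\Gamma$-fixed point $W_S\in F^{\delta_i}$ defines a map $B\Gamma\to X^{\delta_i}_{p,\infty}$. Taking constant maps to the other factors, we get $g_0:B\Gamma\to X_\infty(\delta)$. By (a), its restriction to $K_{D(p)}$ lifts, up to homotopy, to $Z$. Consider the composite
$$g:K_{D(p)}\longrightarrow Z\xrightarrow{\ f\ }Z'\longrightarrow X^{\delta'_{\theta(i)}}_{p,\infty}.$$
On the tautological Chern classes, $g^*$ equals $g_0^*\varphi$.

Let $C\subset\Gamma$ be cyclic. After conjugation, its image lies in the diagonal torus. The complex diagonal torus preserves the component of $(F^{\delta_i})^C$ containing $W_S$, and has a fixed point there by Borel's theorem. A path to this point inside $(F^{\delta_i})^C$ shows that $g_0|_{BC}$ factors, up to homotopy, through one of the maps $BT\to X_\infty(\delta)$ of §2.

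The identities (2.1) and (2.2) hold in $H^*(BT;\mathbb Z)$, so they can be restricted to $BC$. They show that $g$ has type $(\rho_{\varepsilon_i},S^{\nu_i})$. Lemmas 3.2 and 3.1 now give (3.1). ∎

## §4. Three examples

From now on, $q$ is large enough for both Proposition 1.1 and Theorem 3.1. Note that a product of rigid Fano manifolds is again a rigid Fano manifold.

**Example I.** *Conjugate Fano manifolds of different homotopy types.*

Let $p_1,\dots,p_r$ be distinct primes congruent to $1$ modulo $4$.

**Theorem 4.1.** *The $2^r$ manifolds $X_q(\delta)$ are the conjugates of one rigid Fano manifold defined over $\mathbb Q(\sqrt{p_1},\dots,\sqrt{p_r})$. No two of them are homotopy equivalent.*

*Proof.* The Galois group of this field changes the signs of the square roots independently, so the first assertion follows from Proposition 1.1. Suppose that $X_q(\delta)$ and $X_q(\delta')$ are homotopy equivalent. The permutation in Theorem 3.1 is the identity, because the primes are distinct. Every exponent $(p_i-1)/2$ is even, so (3.1) gives $\delta'=\delta$. ∎

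**Corollary 4.1.** *There is a rigid Fano manifold of Picard number two, defined over $\mathbb Q(\sqrt5)$, for which the two embeddings of this field in $\mathbb C$ give complex manifolds that are not homotopy equivalent.* ∎

**Example II.** *A Fano manifold whose homotopy type contains no real manifold.*

Let $p\ge7$ be a prime congruent to $3$ modulo $4$, and let $X=X^+_{p,q}$. Then $\bar X\cong X^-_{p,q}$.

**Theorem 4.2.** *Every homotopy equivalence $X\to X$ fixes $h$ and has degree $+1$. If $q$ is odd, then no compact complex manifold homotopy equivalent to $X$ admits an anti-holomorphic diffeomorphism. In particular, none has a real structure.*

*Proof.* Apply Theorem 3.1 with $\delta'=\delta$. Since $(p-1)/2$ is odd, (3.1) gives $\varepsilon=1$. By Lemma 1.2 the class $h^{pq}\eta^e$ spans the top rational cohomology. The degree is therefore $\varepsilon^{pq}\nu^e=1$, as $e$ is even.

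If $q$ is odd, then so is $\dim X=pq+e$. An anti-holomorphic diffeomorphism of a manifold of this complex dimension has degree $-1$. If the manifold were homotopy equivalent to $X$, we would obtain a self-equivalence of $X$ of degree $-1$. ∎

**Remark 4.1.** For either parity of $q$, formula (1.1) shows that no self-equivalence of $X$ sends $c_1(X)$ to $-c_1(X)$. Hence $X$ and $\bar X$ cannot be joined by any chain of families of compact complex manifolds, although for even $q$ they are orientedly diffeomorphic. For the same reason, a Kähler form on $X$ cannot be taken to its negative by diffeomorphisms and deformations of symplectic forms.

**Example III.** *A real Fano manifold with no maximal model.*

Keep the notation of Example II, with $q$ odd. The rigid Fano manifold $Y=X\times\bar X$ has the real structure that interchanges the factors.

**Theorem 4.3.** *Let $M$ be a compact complex manifold which is either Kähler and homotopy equivalent to $Y$, or deformation equivalent to $Y$. Then no real structure on $M$ is maximal.*

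*Proof.* Let $c$ be a real structure on $M$. There is a class $u\in H^2(M;\mathbb R)$ with $c^*u=-u$ and $u^{\dim M}\ne0$. In the first case take the Kähler class $\kappa-c^*\kappa$, where $\kappa$ is any Kähler class. In the second take $c_1(M)$, whose top power equals that of $c_1(Y)$.

Transport $c$ and $u$ to $Y$ by a homotopy equivalence, and apply Theorem 3.1. Suppose that $\theta$ is the identity. Then (3.1) gives $\varepsilon_1=\varepsilon_2=1$, so $u$ is a linear combination of $\eta_1$ and $\eta_2$. Its top power is a multiple of $\eta_1^d\eta_2^d$, where $d=\dim X$. Since $d$ is odd, this vanishes by Lemma 1.2, a contradiction.

Thus $\theta$ is the transposition, and $c^*h_2=\pm h_1$. The classes $h_1$ and $h_2$ are distinct modulo $2$, so $c$ acts nontrivially on $H^2(M;\mathbb Z/2)$. But a maximal involution acts trivially on mod 2 cohomology; see [DK]. ∎

## §5. Calabi–Yau manifolds and remarks

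**A.** Theorem 3.1 also applies to anticanonical divisors. By Proposition 1.1 and Bertini's theorem, $X^+_{p,q}$ has a smooth anticanonical divisor $Z$ defined over $\mathbb Q(\sqrt{p^*})$. It is admissible and has trivial canonical bundle. By the Lefschetz theorem it is simply connected and has $h^{k,0}=0$ for $0<k<\dim Z$. So $Z$ is a Calabi–Yau manifold in the strict sense.

**Theorem 5.1.** *If $p\equiv1\pmod4$, then $Z$ is not homotopy equivalent to its conjugate under $\sqrt p\mapsto-\sqrt p$. If $p\equiv3\pmod4$ and $q$ is even, then no compact complex manifold homotopy equivalent to $Z$ admits an anti-holomorphic diffeomorphism.*

*Proof.* The conjugate of $Z$ is an admissible submanifold of $X^-_{p,q}$, so the first assertion follows from (3.1).

In the second case, $\dim Z=pq+e-1$ is odd, and every self-equivalence of $Z$ has $\varepsilon=1$. By (1.1) and Lemma 1.2,
$$\int_Zh^{pq-1}\eta^e=(p+q)\int_{X^+_{p,q}}h^{pq}\eta^e\ne0 .$$
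Hence every self-equivalence has degree $\nu^e=1$, and we conclude as in Theorem 4.2. ∎

**B.** The usual invariants do not distinguish the manifolds of Example I. For a smooth projective variety with an algebraic cell decomposition, the cycle map identifies the Chow ring with the integral cohomology ring. Conjugation therefore gives isomorphisms of integral cohomology rings preserving the Chern classes. The profinite homotopy types agree as well, as they do for all conjugate projective manifolds [AM]. The difference lies in which restrictions of Chern classes are realized by maps from skeleta of $B\Gamma$.

**C.** The integer $q_0$ is not explicit, because Lemma 3.2 uses a compactness argument. We do not know the least dimension in which the phenomena of Section 4 occur. Also, our construction involves only composita of quadratic fields. It leaves open whether $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts faithfully on the set of deformation classes of Fano manifolds.

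## References

[Ab] H. Abelson, *Topologically distinct conjugate varieties with finite fundamental group*, Topology 13 (1974), 161–176.

[AM] M. Artin, B. Mazur, *Etale homotopy*, Lecture Notes in Math. 100, Springer, 1969.

[BCG] I. Bauer, F. Catanese, F. Grunewald, *Faithful actions of the absolute Galois group on connected components of moduli spaces*, Invent. Math. 199 (2015), 859–888.

[Bo] R. Bott, *Homogeneous vector bundles*, Ann. of Math. 66 (1957), 203–248.

[BM] W. D. Brownawell, D. W. Masser, *Vanishing sums in function fields*, Math. Proc. Cambridge Philos. Soc. 100 (1986), 427–434.

[Ca] F. Catanese, *Moduli spaces of surfaces and real structures*, Ann. of Math. 158 (2003), 577–592.

[Ch] F. Charles, *Conjugate varieties with distinct real cohomology algebras*, J. Reine Angew. Math. 630 (2009), 125–139.

[DK] A. Degtyarev, V. Kharlamov, *Topological properties of real algebraic varieties: du côté de chez Rokhlin*, Russian Math. Surveys 55 (2000), 735–814.

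[DZ] W. Dwyer, A. Zabrodsky, *Maps between classifying spaces*, in: Algebraic Topology, Barcelona 1986, Lecture Notes in Math. 1298, Springer, 1987, 106–119.

[JMO] S. Jackowski, J. McClure, B. Oliver, *Homotopy classification of self-maps of BG via G-actions, I, II*, Ann. of Math. 135 (1992), 183–270.

[KK] V. Kharlamov, Vik. S. Kulikov, *On real structures of rigid surfaces*, Izv. Math. 66 (2002), 133–150.

[KR] V. Kharlamov, R. Răsdeaconu, *Unexpected loss of maximality: the case of Hilbert square of real surfaces*, arXiv preprint, 2023.

[La] M. Larsen, *On the conjugacy of element-conjugate homomorphisms*, Israel J. Math. 88 (1994), 253–277.

[Sc] S. Schreieder, *Multiplicative sub-Hodge structures of conjugate varieties*, Forum Math. Sigma 2 (2014), e1.

[Se] J.-P. Serre, *Exemples de variétés projectives conjuguées non homéomorphes*, C. R. Acad. Sci. Paris 258 (1964), 4194–4196.

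[SZ] J. Shen, S. Zhang, *Topology of Galois conjugate character varieties*, arXiv:2607.12154.

[Su] D. Sullivan, *Genetics of homotopy theory and the Adams conjecture*, Ann. of Math. 100 (1974), 1–79.

[Wa] S. Wang, *Dimension data, local and global conjugacy in reductive groups*, arXiv:0707.0144.
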